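\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Cs}{\ensuremath{\mathrm{C}^\ast}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\id}{\mathrm{id}}
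\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Selflessness is not preserved by tensor products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a separable selfless $\mathrm{C}^\ast$-algebra whose spatial tensor square is not selfless. Hence the exactness hypothesis in Ozawa's tensor product theorem cannot be dropped. The algebra is simple, unital, quasidiagonal and UHF-stable, and its only $2$-quasitrace is a trace, whereas its tensor square carries a $2$-quasitrace which is not linear. We also find a non-linear $2$-quasitrace on the maximal tensor square of a free semicircular $\mathrm{C}^\ast$-algebra. The proofs combine the Borsuk--Ulam theorem with a perturbation theorem for representations of free semicircular systems and a weak-type inequality on the full Fock space.
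\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

\subsection*{Context and motivation}
Let $A$ be a unital \Cs-algebra and let $\rho$ be a state on $A$ with faithful GNS-representation. Following Robert \cite{Rob25}, the \Cs-probability space $(A,\rho)$ is called \emph{selfless} if the diagonal embedding of $A$ into one of its norm ultrapowers extends to a state-preserving embedding of a reduced free product $(A,\rho)\star(C,\gamma)$ with $C\neq\C$. This property led to the solution of the strict comparison problem for reduced free group \Cs-algebras \cite{AGKP25}, and it has since become a central regularity condition for simple non-nuclear \Cs-algebras. If $\rho$ is a trace, it holds precisely when $A$ is simple, infinite-dimensional and monotracial, and has strict comparison with respect to $\rho$ \cite{Rob25,Rob26}. Tracial selfless algebras are therefore viewed as the \Cs-algebraic counterparts of $\mathrm{II}_1$ factors.

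One of the first things to ask of such a class is whether it is closed under tensor products. Ozawa proved that this is the case for separable exact algebras \cite[Theorem~2]{Oza25}. Exactness enters because the natural map $A^{\mathcal U}\odot B\to(A\otimes B)^{\mathcal U}$ need not be continuous for the spatial norm, and Ozawa introduced \emph{complete selflessness} in order to get around this. Gao, Junge, Kunnawalkam Elayavalli, Patchell and Robert showed that, for tracial factors, it suffices for one of the two to be exact or completely selfless \cite{GJKPR26}; see also \cite{GR26}. Klisse and Pagliero characterised complete selflessness by compression relations and verified it for many examples \cite{KP26}.

These results leave open whether any additional hypothesis is needed at all. More generally, Kunnawalkam Elayavalli asks in \cite{KE26} whether the tensor product of a selfless algebra with a simple monotracial algebra is always selfless.

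\subsection*{The main theorem}
We show that the answer is negative already for the tensor product of a selfless algebra with itself. Throughout, $\otimes$ denotes the spatial tensor product and \emph{quasitrace} means normalised $2$-quasitrace.

\begin{maintheorem}\label{MainTheorem}
There exists a separable, simple, unital, quasidiagonal \Cs-algebra $A\cong A\otimes M_{2^\infty}$ with a unique tracial state $\tau_A$ such that the following statements hold:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item The \Cs-probability space $(A,\tau_A)$ is selfless, and $\tau_A$ is the only quasitrace on $A$.
\item The algebra $A\otimes A$ does not have strict comparison with respect to its unique tracial state, and it is not selfless with respect to any state.
\item The algebra $A\otimes A$ admits a quasitrace which is not a trace.
\end{enumerate}
\end{maintheorem}

Quasitraces on exact \Cs-algebras are traces by a theorem of Haagerup \cite{Haa14}. The existence of non-linear quasitraces was established only recently by OpenAI \cite{OAI26}; see the account of Blackadar and R{\o}rdam \cite{BR26}. A factor which already carries one is an evident obstacle to selflessness of a tensor product. In Theorem~\ref{MainTheorem} the factors carry none, and the non-linearity is created by the tensor product. In particular, the property that all quasitraces are traces is not preserved by spatial tensor products. Our proof does not use the results of \cite{OAI26}.

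\subsection*{An obstruction for strongly convergent matrices}
Theorem~\ref{MainTheorem} is deduced from a statement about matrices. Let $s=(s_1,\dots,s_r)$ be a free semicircular system, let $\cS$ be the \Cs-algebra it generates, and let $\cP$ be the algebra of polynomials in $r$ non-commuting selfadjoint variables. One has $\|\sum_i s_i\otimes s_i\|\le4\sqrt r$. If two sequences of matrix tuples converge strongly to $s$, the corresponding tensor sums can nevertheless have much larger eigenvalues. This phenomenon is familiar from the work of Junge and Pisier \cite{JP95}. We show that vectors witnessing it can be found in the kernel of any sufficiently underdetermined polynomial matrix.

\begin{maintheorem}\label{MatrixTheorem}
There exist absolute constants $\theta\in(0,1)$ and $r_0\ge 4^6$ with the following property. Let $r\ge r_0$, let $m<\theta n$, and let $x$ be an $m\times n$ matrix over $\cP\odot\cP$. Then there exist sequences $(a^{(j)})_j$ and $(b^{(j)})_j$ of $r$-tuples of Hermitian matrices, each converging strongly to $s$, and unit vectors $\xi_j$ such that, for every $j$,
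\[
x(a^{(j)},b^{(j)})\,\xi_j=0,\qquad
\Bigl\langle\xi_j,\Bigl(1_n\otimes\sum_{i=1}^r a_i^{(j)}\otimes b_i^{(j)}\Bigr)\xi_j\Bigr\rangle\ge2r^{2/3}.
\]
\end{maintheorem}

To prove this, we regard the unknown vector as a rectangular matrix $\zeta$ and let the second tuple depend on it:
\[
b_i(\zeta)=g_i+\varepsilon\,\zeta^*a_i\zeta .
\]
Here $a$ and $g$ are matrix models of $s$, with $g$ much larger than $a$. The tuple $b(\zeta)$ is even in $\zeta$, so the equation to be solved is odd and the Borsuk--Ulam theorem applies. The use of topological obstructions to defeat comparison goes back to Villadsen \cite{Vil98}, and it also underlies \cite{OAI26}. The new difficulty is that $b(\zeta)$ must remain a model of $s$ to arbitrary accuracy, although we have no control over where the zero $\zeta$ lies.

We overcome this in two steps. Proposition~\ref{prop:perturbation} shows that the perturbation creates no new spectrum for any polynomial, provided that a certain Toeplitz operator built from $\zeta$ is bounded and $\varepsilon$ is of order $r^{-1/4}$. It is in the spirit of Kato's smooth perturbations \cite{Kat66}, and its proof interpolates between rows and columns as in \cite{Pis96}. Proposition~\ref{prop:selection} shows that odd maps have zeros satisfying this Toeplitz bound. It dualises a weak-type $(1,1)$ inequality, a device borrowed from Davie and {\O}ksendal \cite{DO82}. The passage from matrices to a simple \Cs-algebra uses an inductive limit of the kind considered by Dadarlat \cite{Dad00} and Brown \cite{Bro07}.

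\subsection*{An application to maximal tensor products}
The algebra $\cS$ is exact and completely selfless \cite[Theorem~6.3]{KP26}. Our construction shows that neither property controls the \Cs-algebra generated by two commuting copies of it.

\begin{maincorollary}\label{MaxCorollary}
For $r\ge r_0$, the \Cs-algebra $\cS\otimes_{\max}\cS$ admits a quasitrace which is not a trace.
\end{maincorollary}

We point out two limitations. Being UHF-stable, the algebra $A\otimes A$ in Theorem~\ref{MainTheorem} still has strict comparison with respect to the set of all its quasitraces. Moreover, $A$ is not a reduced group \Cs-algebra, and we do not address the question whether all \Cs-simple groups are \Cs-selfless.

\subsection*{Statement on the use of AI}
The mathematics and the text of this article were produced by an AI system.

\section{Preliminaries and notation}

\subsection{General notation}
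We write $\odot$ for the algebraic tensor product, $\tr$ and $\Tr$ for the normalised and the unnormalised trace of a matrix, and $y^\tp$ for the transpose. Inner products are linear in the second variable. The space $M_{k,N}$ of complex $k\times N$ matrices carries the inner product $\langle\xi,\zeta\rangle=\tr(\zeta\xi^*)$. We identify it with $\C^k\otimes\C^N$ in such a way that
\[
(F\otimes y)\,\zeta=F\zeta y^\tp\qquad\text{for }F\in M_k,\ y\in M_N .
\]
In a von Neumann algebra with a given faithful normal finite trace, the \emph{rank} of an element is the trace of its support projection. The rank is subadditive, invariant under adjoints, and does not increase under multiplication.

\subsection{Quasitraces, comparison and selflessness}
We use the following basic facts from \cite{BH82}; see also \cite[Section~1]{BR26}. Quasitraces on a unital \Cs-algebra are continuous, order-preserving, and linear on commutative \Cs-subalgebras. They form a compact set in the topology of pointwise convergence. A quasitrace which vanishes on a closed ideal descends to the quotient.

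For positive elements we write $c\precsim b$ if $x_n^*bx_n\to c$ for some sequence $(x_n)_n$, and we put $d_\rho(c):=\lim_n\rho(c^{1/n})$. A simple unital \Cs-algebra has \emph{strict comparison} with respect to a non-empty set of quasitraces if $c\precsim b$ whenever $b,c$ are positive matrices over it with $d_\rho(c)<d_\rho(b)$ for all $\rho$ in that set.

\begin{theorem}\label{thm:cited}
Let $D$ be a unital \Cs-algebra.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item \textup{(\cite{Haa14})} If $D$ is exact, then every quasitrace on $D$ is a trace.
\item \textup{(\cite[Theorem~5.2]{Ror92})} If $D\cong D\otimes M_{2^\infty}$ is simple and admits a quasitrace, then $D$ has strict comparison with respect to the set of all its quasitraces.
\item \textup{(\cite[Theorem~3.1]{Rob25}, \cite[Theorem~1.1]{Rob26})} For a tracial state $\rho$, the pair $(D,\rho)$ is selfless if and only if $D$ is simple and infinite-dimensional, $\rho$ is its only tracial state, and $D$ has strict comparison with respect to $\rho$.
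\item \textup{(\cite[Theorem~3.1]{Rob25}, \cite[Theorem~2]{Gou26})} If $(D,\rho)$ is selfless and $\rho$ is not tracial, then $D$ is simple and purely infinite.
\end{enumerate}
\end{theorem}

If two unital \Cs-algebras have unique tracial states, then the product state is the only tracial state on their spatial tensor product and on their maximal tensor product. Indeed, for a trace $\sigma$ and $b\ge0$, the functional $a\mapsto\sigma(a\otimes b)$ is a positive trace.

\subsection{Free semicircular systems}
Fix $r\ge2$. Words are taken in the alphabet $\{1,\dots,r\}$. We denote by $\emptyset$ the empty word, by $|w|$ the length of $w$, and by $\bar w$ its reversal. For a tuple $y$ and $w=w_1\cdots w_l$, put $y_w:=y_{w_1}\cdots y_{w_l}$.

The full Fock space $\cF$ has an orthonormal basis $(e_w)_w$ indexed by words, with vacuum vector $\Omega=e_\emptyset$. Put $\ell_ie_w:=e_{iw}$, $s_i:=\ell_i+\ell_i^*$ and $\cS:=\Cs(1,s_1,\dots,s_r)$, and let $\tau$ be the vacuum trace on $\cS''$. The algebra $\cS$ is exact, being a subalgebra of the Cuntz--Toeplitz algebra. It is simple and $\tau$ is its only tracial state; see for instance \cite[Theorem~6.3]{KP26} with $q=0$. Since $\ell_i^*\ell_j=\delta_{ij}$, we have
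\begin{equation}\label{eq:column}
\Bigl\|\sum_i\ell_i\otimes y_i\Bigr\|^2=\Bigl\|\sum_iy_i^*y_i\Bigr\|
\end{equation}
for all operators $y_i$. In particular, $\|\sum_is_i\otimes s_i\|\le4\sqrt r$.

Let $\cP=\C\langle X_1,\dots,X_r\rangle$. We call an $r$-tuple $b$ of bounded selfadjoint operators \emph{admissible} if $\|P(b)\|\le\|P(s)\|$ for all $P\in\cP$, that is, if it defines a representation of $\cS$. A sequence of $r$-tuples $h^{(j)}$ of Hermitian matrices \emph{converges strongly} to $s$ if $\|P(h^{(j)})\|\to\|P(s)\|$ and $\tr(P(h^{(j)}))\to\tau(P(s))$ for all $P\in\cP$.

Because $\cS$ is simple and monotracial, a bounded sequence converges strongly to $s$ if and only if its ultraproduct along every free ultrafilter is admissible. In that case the norms of matrices over $\cP$ converge as well. The transposed tuples then also converge strongly to $s$, since the $s_i$ have real matrix entries.

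By \cite{HT05} there are tuples $g^{(N)}$ of Hermitian $N\times N$ matrices converging strongly to $s$. We fix such a sequence and only consider $N$ so large that
\begin{equation}\label{eq:models}
\|g_i^{(N)}\|\le3,\qquad\tr\bigl((g_i^{(N)})^2\bigr)\ge\tfrac9{10}\qquad\text{for }1\le i\le r.
\end{equation}

\subsection{Power series and Wick polynomials}
We consider formal power series $F=\sum_wF_wz_w$ in non-commuting variables $z_1,\dots,z_r$, which commute with the coefficients. For a tuple $y$ we write $F(y):=\sum_wF_w\otimes y_w$ whenever the sum is finite.

Let $\cF_d\subseteq\cF$ be the span of the $e_w$ with $|w|\le d$. Let $L=L^{(d)}$ be the tuple of compressions of $\ell_1,\dots,\ell_r$ to $\cF_d$, and put $L^*:=(L_1^*,\dots,L_r^*)$. Thus $(L^*)_w=(L_{\bar w})^*$. Words of length greater than $d$ vanish on both tuples, so $F\mapsto F(L)$ and $F\mapsto F(L^*)$ are algebra homomorphisms defined on all power series. For $d\le d'$ the operator $F(L^{(d)})$ is a compression of $F(L^{(d')})$, and also of $F(\ell)$ if $F$ is a polynomial. If the coefficients of $F$ act on $\cH$, then
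\begin{equation}\label{eq:coefficients}
\sum_{|w|\le d}F_w^*F_w\quad\text{is the compression of}\quad F(L)^*F(L)\quad\text{to }\cH\otimes\Omega .
\end{equation}

The \emph{Wick polynomials} $U_w\in\cP$ are defined by $U_\emptyset=1$, $U_i=X_i$ and
\[
U_{ijw}=X_iU_{jw}-\delta_{ij}U_w .
\]
They form a basis of $\cP$ and satisfy $U_w(s)\Omega=e_w$. The recursion is equivalent to
\begin{equation}\label{eq:generating}
\sum_wU_wz_w=\Bigl(1-\sum_iX_iz_i+\sum_iz_i^2\Bigr)^{-1},
\end{equation}
which shows that $U_w^*=U_{\bar w}$. Since $U_w$ has real coefficients, we also have $U_w(g^\tp)^\tp=U_{\bar w}(g)$ for tuples of matrices. For a polynomial $G=\sum_wG_wz_w$ and a tuple $h$ we put
\[
\widehat G(h):=\sum_wG_w\otimes U_w(h).
\]

\section{Perturbations of semicircular systems}

In this section we give a criterion for a perturbation of an admissible tuple to remain admissible. The exponent $1/4$ in the statement is essential: the proof of Theorem~\ref{MatrixTheorem} requires $\varepsilon$ to be much larger than $r^{-1/2}$.

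\begin{proposition}\label{prop:perturbation}
Let $a$ and $g$ be admissible tuples on Hilbert spaces $\cH$ and $\cK$ respectively, let $\zeta\in\cB(\cK,\cH)$, and put
\[
K:=\sum_w\zeta U_w(g)\zeta^*\,z_w .
\]
Assume that $\Lambda>0$ satisfies $\|K(L^{(d)})\|\le\Lambda$ for every $d$, and set $\varepsilon:=(4\Lambda r^{1/4})^{-1}$. Then the tuple given by $b_i:=g_i+\varepsilon\,\zeta^*a_i\zeta$ is admissible.
\end{proposition}

\begin{proof}
Put $K':=\sum_w\zeta U_w(b)\zeta^*z_w$ and $\alpha:=\sum_ia_iz_i$. By \eqref{eq:generating} and the resolvent identity, $K'=K+\varepsilon K\alpha K'$. Since $\alpha$ has no constant term,
\begin{equation}\label{eq:neumann}
K'=\sum_{j\ge0}(\varepsilon K\alpha)^jK .
\end{equation}

\emph{Claim.} For every $P\in\cP$ we have $\|\zeta P(b)\zeta^*\|\le2\Lambda\|P(s)\Omega\|$.

\vspace{1mm}

\emph{Proof of the claim.} We may assume that $P=\sum_w\gamma_wU_w$ with $\sum_w|\gamma_w|^2=1$ and $\gamma_w=0$ for $|w|>d$. Define the Hankel operator $\Gamma\in\cB(\cF_d)$ by $\langle e_u,\Gamma e_w\rangle:=\gamma_{\bar uw}$. Then
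\[
\Gamma L_i=L_i^*\Gamma,\qquad\langle\Omega,\Gamma L_w\Omega\rangle=\gamma_w,\qquad\|\Gamma\Omega\|=\|\Gamma^*\Omega\|=1.
\]
Put $D:=1\otimes|\Gamma|$ and consider the seminorm $\|\eta\|_D:=\|D^{1/2}\eta\|$.

Let $F$ be a power series with coefficients acting on some Hilbert space. From $(1\otimes\Gamma)F(L)=F(L^*)(1\otimes\Gamma)$ we obtain
\[
F(L)^*D^2F(L)\le\|F(L^*)\|^2D^2 .
\]
Every operator $T$ satisfies $(T^*DT)^2\le\|T\|^2\,T^*D^2T$. As the square root is operator monotone, it follows that
\begin{equation}\label{eq:interpolation}
F(L)^*DF(L)\le\|F(L)\|\,\|F(L^*)\|\,D .
\end{equation}

Since $K_{\bar w}=K_w^*$, we have $K(L^*)=K(L)^*$. So by \eqref{eq:interpolation} the operator $K(L)$ has norm at most $\Lambda$ with respect to $\|\cdot\|_D$.

Next, \eqref{eq:column} gives $\|\sum_i\ell_i\otimes L_i\|\le\sqrt r$ and $\|\sum_i\ell_i\otimes L_i^*\|\le1$. Apply \eqref{eq:interpolation} to $F=\sum_i\ell_iz_i$ and to $F=\sum_i\ell_i^*z_i$. In both cases $\|F(L)\|\,\|F(L^*)\|\le\sqrt r$, so $F(L)$ has norm at most $r^{1/4}$ with respect to $\|\cdot\|_D$. Adding the two operators, we obtain
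\[
\Bigl(\sum_is_i\otimes L_i\Bigr)^*D\Bigl(\sum_is_i\otimes L_i\Bigr)\le4\sqrt r\,D .
\]
This is an inequality in $\cS\otimes\cB(\cF_d)$, so it remains true with the admissible tuple $a$ in place of $s$. Thus $\alpha(L)$ has norm at most $2r^{1/4}$ with respect to $\|\cdot\|_D$. Since $2\varepsilon\Lambda r^{1/4}=1/2$, the expansion \eqref{eq:neumann} yields
\[
\|K'(L)\eta\|_D\le2\Lambda\|\eta\|_D\qquad\text{for }\eta\in\cH\otimes\cF_d .
\]

Finally, $\langle\Omega,|\Gamma|\Omega\rangle\le1$ and $\langle\Omega,|\Gamma^*|\Omega\rangle\le1$, and $\Gamma=|\Gamma^*|^{1/2}u|\Gamma|^{1/2}$ for a partial isometry $u$. For unit vectors $v,v'\in\cH$ we therefore have
\begin{align*}
|\langle v',\zeta P(b)\zeta^*v\rangle|
&=|\langle v'\otimes\Omega,(1\otimes\Gamma)K'(L)(v\otimes\Omega)\rangle|\\
&\le\|K'(L)(v\otimes\Omega)\|_D\le2\Lambda\|v\otimes\Omega\|_D\le2\Lambda .
\end{align*}
This proves the claim.

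\vspace{1mm}

By the claim, for every $v\in\cH$ the functional $P(s)\mapsto\langle\zeta^*v,P(b)\zeta^*v\rangle$ extends to a bounded positive functional on $\cS$. Its GNS-representation is the restriction of $b$ to the cyclic subspace generated by $\zeta^*v$, so this restriction is admissible. Let $\cK_0$ be the closed span of these cyclic subspaces. The restriction of $b$ to $\cK_0$ is equivalent to a subrepresentation of their direct sum, hence admissible as well. The subspace $\cK_0^\perp$ is invariant under $b$ and contained in $\ker\zeta$. On it the tuples $b$ and $g$ coincide. Thus $b$ is admissible.
\end{proof}

\section{A weak-type inequality}

We now prove the estimate which is dual to the Toeplitz bound in Proposition~\ref{prop:perturbation}. It is an endpoint inequality of the type that arises for the free Hilbert transforms of Mei and Ricard \cite{MR17}. The argument adapts the classical proof of Kolmogorov's inequality through analytic functions with positive real part; compare \cite{Ran98}. It will be important that the constants do not depend on $r$.

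The map $G\mapsto\widehat G(s)$ is not multiplicative, so we first realise it as a corner of a homomorphism. Let $(e_{ij})_{0\le i,j\le r}$ be the matrix units of $M_{r+1}$, and define a tuple $C$ by
\[
C_i:=e_{00}\otimes s_i-e_{0i}\otimes1+e_{i0}\otimes1\in M_{r+1}\otimes\cS .
\]
We equip $M_k\otimes\cS''$ with the trace $\tr\otimes\tau$, and $M_k\otimes M_{r+1}\otimes\cS''$ with the trace $\tr\otimes\Tr\otimes\tau$. For a power series with coefficients in $M_k$ we put $\|F\|_2^2:=\sum_w\tr(F_w^*F_w)$.

\begin{lemma}\label{lem:companion}
Let $F$ be a polynomial with coefficients in $M_k$. The $(0,0)$-entry of $F(C)$ is $\widehat F(s)$. If $F_\emptyset=0$, then $\|F(C)\|_2\le2\|F\|_2$.
\end{lemma}

\begin{proof}
For $j\ge1$ we have
\[
(C_{iw})_{00}=s_i(C_w)_{00}-(C_w)_{i0},\qquad(C_{iw})_{j0}=\delta_{ij}(C_w)_{00}.
\]
By induction, $(C_w)_{00}=U_w(s)$. Since the $U_w(s)$ are orthonormal, it also follows that the zeroth column of $F(C)$ has squared $2$-norm at most $2\|F\|_2^2$, for every polynomial $F$.

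For $j\ge1$, the $j$-th column of $C_{wi}$ is $-\delta_{ij}$ times the zeroth column of $C_w$. If $F_\emptyset=0$, the $j$-th column of $F(C)$ therefore has squared $2$-norm at most $2\sum_w\tr(F_{wj}^*F_{wj})$. Summing over all columns gives the estimate.
\end{proof}

\begin{lemma}\label{lem:weak}
Let $G$ be a polynomial with coefficients in $M_k$ such that $\re G(\ell)\ge0$ and $G_\emptyset\ge0$. For every $t>0$, the element $\widehat G(s)\in M_k\otimes\cS''$ is the sum of an element of norm at most $3t$ and an element of rank at most $17\,\tr(G_\emptyset)/t$.
\end{lemma}

\begin{proof}
By scaling we may assume that $t=1$. Put $\mu:=\tr(G_\emptyset)$ and define power series
\[
u:=(1+G)^{-1}(1+G_\emptyset),\qquad y:=1-u .
\]
Then $y_\emptyset=0$ and
\begin{equation}\label{eq:factorisation}
G-G_\emptyset=y+Gy .
\end{equation}

For any $d$, the operator $J:=1+G(L^{(d)})$ satisfies $\re J\ge1$. Hence
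\[
(J^{-1})^*J^{-1}\le(J^{-1})^*(\re J)J^{-1}=\re(J^{-1}).
\]
The compression of $J^{-1}$ to $\C^k\otimes\Omega$ is $(1+G_\emptyset)^{-1}$. So \eqref{eq:coefficients} gives $\sum_{|w|\le d}u_w^*u_w\le1+G_\emptyset$. As $u_\emptyset=1$, we conclude that $\|y\|_2^2\le\mu$.

By Lemma~\ref{lem:companion}, the series $Y:=\sum_wy_w\otimes C_w$ converges in $L^2$, and $\|Y\|_2^2\le4\mu$. Left multiplication by the polynomial $G$ is $\|\cdot\|_2$-bounded, so \eqref{eq:factorisation} implies
\[
G(C)-G_\emptyset\otimes1=Y+G(C)Y .
\]
Regard $Y$ as an affiliated operator and let $p:=1_{[0,1/2]}(|Y|)$. Then $\|Yp\|\le1/2$, and $1-p$ has trace at most $16\mu$. With $e:=1\otimes e_{00}\otimes1$ we obtain
\[
eG(C)(1-Yp)=G_\emptyset\otimes e_{00}\otimes1+eYp+e(1+G(C))Y(1-p).
\]
The first summand on the right is the sum of a contraction and an element of rank at most $\mu$. The second has norm at most $1/2$. The third is bounded, because all other terms are, and it has rank at most $16\mu$. Now multiply on the right by $(1-Yp)^{-1}e$, which has norm at most $2$, and use Lemma~\ref{lem:companion} to identify $eG(C)e$ with $\widehat G(s)$.
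\end{proof}

For $k,d\ge1$, let $\fB_{k,d}$ be the unit ball of $M_k\otimes\cB(\cF_d)$ in the norm $\|Z\|_1:=(\tr\otimes\Tr)(|Z|)$. To $Z\in M_k\otimes\cB(\cF_d)$ we associate the polynomial $G^Z$ with coefficients
\[
G^Z_w:=(\id\otimes\Tr)\bigl(Z(1\otimes L_{\bar w})\bigr)\in M_k .
\]

\begin{proposition}\label{prop:weak}
For every $Z\in\fB_{k,d}$ and $t>0$,
\[
(\tr\otimes\tau)\Bigl(1_{(t,\infty)}\bigl(\re\widehat{G^Z}(s)\bigr)\Bigr)\le\frac{816}t .
\]
\end{proposition}

\begin{proof}
Suppose first that $Z\ge0$. Then $\Phi(y):=(\id\otimes\Tr)(Z(1\otimes y^\tp))$ defines a completely positive map $\cB(\cF_d)\to M_k$. Since the $L_i$ are real matrices, $G_w^Z=\Phi((L^*)_w)$. Thus
\[
G^Z(\ell)=(\Phi\otimes\id)\bigl((1-T)^{-1}\bigr),\qquad\text{where }T:=\sum_iL_i^*\otimes\ell_i .
\]
The operator $T$ is nilpotent, and it is a contraction by \eqref{eq:column}. So $(1-T)^{-1}$ has positive real part, and $\re G^Z(\ell)\ge0$. Moreover $G^Z_\emptyset\ge0$ and $\tr(G_\emptyset^Z)=\|Z\|_1$. Hence Lemma~\ref{lem:weak} applies to $G^Z$.

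A general $Z\in\fB_{k,d}$ can be written as $\sum_{\nu=0}^3\mathrm i^\nu Z_\nu$ with $Z_\nu\ge0$ and $\sum_\nu\|Z_\nu\|_1\le2$. Apply Lemma~\ref{lem:weak} with parameter $t/12$ to each $G^{Z_\nu}$, add up, and take real parts. This gives $\re\widehat{G^Z}(s)=h_1+h_2$, where $\|h_1\|\le t$ and $h_2$ has rank at most $2\cdot17\cdot2\cdot12/t=816/t$. The range of $1_{(t,\infty)}(h_1+h_2)$ meets $\ker h_2$ trivially, and the assertion follows.
\end{proof}

\section{Zeros of odd maps}

This section contains the proof of Theorem~\ref{MatrixTheorem}. From now on we fix the constants
\[
\eta:=10^{-2},\qquad\Lambda:=10^8 .
\]
We need two standard tools. The first is Milman's argument for Dvoretzky's theorem, and it determines the constant $\theta$. For an operator $R$ on a finite-dimensional Hilbert space we write $\|R\|_2:=\tr(R^*R)^{1/2}$.

\begin{lemma}\label{lem:dvoretzky}
There is an absolute constant $\theta\in(0,1)$ such that the following holds for every $J\ge1$ and all $n$ which are sufficiently large in terms of $J$. Let $\mathcal R$ be a set of contractions on $\C^n$ which contains an $\eta/4$-net, for the operator norm, with at most $J$ elements. Then there is a subspace $E\subseteq\C^n$ of dimension at least $\theta n$ such that $\|R\xi\|\ge\|R\|_2-\eta$ for all $R\in\mathcal R$ and all unit vectors $\xi\in E$.
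\end{lemma}

\begin{proof}
For a contraction $R$, the function $\xi\mapsto\|R\xi\|$ on the unit sphere is $1$-Lipschitz and has quadratic mean $\|R\|_2$. By concentration of measure \cite{MS86}, the set on which it is smaller than $\|R\|_2-\eta/4$ has measure at most $\kappa^{-1}e^{-\kappa n}$, for an absolute constant $\kappa>0$.

Choose $\theta$ with $2\theta\log(9/\eta)<\kappa$. The unit sphere of a fixed subspace of dimension $\lceil\theta n\rceil$ has an $\eta/4$-net with at most $(9/\eta)^{2\lceil\theta n\rceil}$ points. Rotate this subspace by a Haar-distributed unitary. For large $n$, the union bound shows that with positive probability $\|R\xi\|\ge\|R\|_2-\eta/4$ for all $R$ and $\xi$ in the two nets. Passing to arbitrary $R$ and $\xi$ costs at most $3\eta/4$.
\end{proof}

The second tool combines the theorems of Borsuk--Ulam and Brouwer.

\begin{lemma}\label{lem:borsuk}
Let $\fB\subseteq\R^q$ be non-empty, compact and convex. Let $\sigma\colon S^p\times\fB\to\R^p$ and $\Psi\colon S^p\times\fB\to\fB$ be continuous maps with $\sigma(-\xi,Z)=-\sigma(\xi,Z)$ and $\Psi(-\xi,Z)=\Psi(\xi,Z)$. Then there is a point $(\xi,Z)$ with $\sigma(\xi,Z)=0$ and $\Psi(\xi,Z)=Z$.
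\end{lemma}

\begin{proof}
Let $Q\subseteq\R^q$ be a closed ball about the origin whose interior contains $\fB$. Extend $\sigma$ and $\Psi$ to $S^p\times Q$ by composing with a retraction $Q\to\fB$. For $0\le t\le1$ the maps
\[
(\xi,Z)\longmapsto\bigl((1-t)\sigma(\xi,Z)+t(\xi_1,\dots,\xi_p),\;Z-(1-t)\Psi(\xi,Z)\bigr)
\]
define sections of a vector bundle of rank $p+q$ over $\R\mathrm P^p\times Q$, namely the sum of $p$ tautological and $q$ trivial line bundles. None of them vanishes on the boundary. For $t=1$ there is exactly one zero, and it is transverse. By homotopy invariance of the mod $2$ intersection number with the zero section \cite[Chapter~5]{Hir76}, the section for $t=0$ has a zero. At this zero, $Z=\Psi(\xi,Z)$ lies in $\fB$.
\end{proof}

For $\zeta\in M_{k,N}$ we write $K_\zeta:=\sum_w\zeta U_w(g^{(N)})\zeta^*z_w$. The next result provides zeros of odd maps which satisfy the hypothesis of Proposition~\ref{prop:perturbation} and have few small singular values.

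\begin{proposition}\label{prop:selection}
Let $k,d\ge1$, and let $N$ be sufficiently large in terms of $k$, $d$ and the fixed sequence $(g^{(N)})_N$. For every $p<\theta kN$ and every continuous odd map $\sigma\colon M_{k,N}\to\C^p$ there exists $\zeta\in M_{k,N}$ satisfying the following conditions:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $\sigma(\zeta)=0$ and $\tr(\zeta\zeta^*)\le1$.
\item $\|K_\zeta(L^{(d)})\|\le\Lambda$.
\item The projection $1_{[0,1/4]}(\zeta\zeta^*)$ has normalised trace at most $1/625$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $g:=g^{(N)}$ and $\fB:=\fB_{k,d}$. For $Z\in\fB$ consider the selfadjoint operator $\Theta_Z:=\re\widehat{G^Z}(g^\tp)$ on $M_{k,N}$. For every $\zeta\in M_{k,N}$,
\begin{equation}\label{eq:duality}
\langle\zeta,\Theta_Z\zeta\rangle=\re\sum_w\tr\bigl(G_w^Z\,\zeta U_{\bar w}(g)\zeta^*\bigr)=\re\,(\tr\otimes\Tr)\bigl(ZK_\zeta(L)\bigr).
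\end{equation}
Choose a continuous function $\varphi\colon\R\to[0,1]$ which equals $1$ on $(-\infty,\Lambda/2]$ and vanishes on $[\Lambda,\infty)$. The contractions $Y_Z:=\varphi(\Theta_Z)$ satisfy
\begin{equation}\label{eq:cutoff}
Y_Z\Theta_ZY_Z\le\Lambda .
\end{equation}

\emph{Claim.} For large $N$ there is a subspace $E\subseteq M_{k,N}$ of dimension at least $\theta kN$ such that $\zeta=Y_Z\xi$ satisfies (c) for all $Z\in\fB$ and all unit vectors $\xi\in E$.

\vspace{1mm}

\emph{Proof of the claim.} By \eqref{eq:models}, the real-linear maps $Z\mapsto\Theta_Z$ are bounded uniformly in $N$. Approximating $\varphi$ by polynomials, we see that the maps $Z\mapsto Y_Z$ are equicontinuous on $\fB$ for the operator norm. For fixed $Z$, the convergence of $g^\tp$ to $s$ and Proposition~\ref{prop:weak} give
\[
\lim_{N\to\infty}\|1-Y_Z\|_2^2\le\frac{1632}\Lambda<\frac{\eta^2}4 .
\]
Since $\fB$ is compact, $\|1-Y_Z\|_2\le\eta$ for all $Z\in\fB$ once $N$ is large.

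Let $\mathcal R$ be the set of operators $(f\otimes1)Y_Z$, where $Z\in\fB$ and $f\in M_k$ is a projection. By equicontinuity and compactness, $\mathcal R$ contains an $\eta/4$-net whose size is bounded independently of $N$. Let $E$ be the subspace provided by Lemma~\ref{lem:dvoretzky}. If $\xi\in E$ is a unit vector and $\zeta=Y_Z\xi$, then for every projection $f\in M_k$,
\[
\tr(f\zeta\zeta^*)^{1/2}\ge\|(f\otimes1)Y_Z\|_2-\eta\ge\tr(f)^{1/2}-2\eta .
\]
For $f=1_{[0,1/4]}(\zeta\zeta^*)$ the left-hand side is at most $\tr(f)^{1/2}/2$. Hence $\tr(f)\le16\eta^2=1/625$, which proves the claim.

\vspace{1mm}

Let $\Pi$ be the nearest-point projection onto $\fB$ for the real inner product $\re\,(\tr\otimes\Tr)(Z_1^*Z_2)$. The unit sphere of $E$ contains a great sphere $S^{2p}$. On $S^{2p}\times\fB$ we apply Lemma~\ref{lem:borsuk} to the maps
\[
(\xi,Z)\longmapsto\sigma(Y_Z\xi),\qquad(\xi,Z)\longmapsto\Pi\bigl(Z+K_{Y_Z\xi}(L)^*\bigr),
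\]
which are odd and even in $\xi$ respectively. We obtain $(\xi,Z)$ such that $\zeta:=Y_Z\xi$ satisfies (a) and (c), and such that $Z=\Pi(Z+K_\zeta(L)^*)$. The last equation says that $Z$ maximises the functional $Z'\mapsto\re\,(\tr\otimes\Tr)(Z'K_\zeta(L))$ on $\fB$. The maximum equals $\|K_\zeta(L)\|$. By \eqref{eq:duality} and \eqref{eq:cutoff},
\[
\|K_\zeta(L)\|=\langle\xi,Y_Z\Theta_ZY_Z\xi\rangle\le\Lambda ,
\]
which is (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MatrixTheorem}]
Let $\theta$ be as in Lemma~\ref{lem:dvoretzky} and put $\varepsilon:=(4\Lambda r^{1/4})^{-1}$. For large $j$ put $a^{(j)}:=g^{(j)}$, $k:=nj$ and $\tilde a_i:=1_n\otimes a_i^{(j)}\in M_k$. Choose $N=N_j\ge j$ so large that Proposition~\ref{prop:selection} holds for this $k$ and for $d=j$. For $\zeta\in M_{k,N}$ define
\[
b_i(\zeta):=g_i^{(N)}+\varepsilon\,\zeta^*\tilde a_i\zeta,\qquad
\sigma(\zeta):=x\bigl(a^{(j)},b(\zeta)^\tp\bigr)\,\zeta\in\C^m\otimes\C^j\otimes\C^N .
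\]
The map $\sigma$ is continuous and odd, and $mjN<\theta kN$. Let $\zeta_j$ be the zero provided by Proposition~\ref{prop:selection}. It is non-zero by (c). Let $\xi_j$ be its normalisation, and put $b^{(j)}:=b(\zeta_j)^\tp$. Then $x(a^{(j)},b^{(j)})\xi_j=0$.

We first show that $(b^{(j)})_j$ converges strongly to $s$. By (b), the operators $\zeta_j\colon\C^{N_j}\to\C^{nj}$ have norm at most $\Lambda^{1/2}$. Fix a free ultrafilter and pass to the ultraproducts of these Hilbert spaces. The tuples $1_n\otimes a^{(j)}$ and $g^{(N_j)}$ induce admissible tuples, and $(\zeta_j)_j$ induces a bounded operator. For each fixed $d$ we have $\|K_{\zeta_j}(L^{(d)})\|\le\Lambda$ whenever $j\ge d$, so the hypothesis of Proposition~\ref{prop:perturbation} is satisfied. Thus the ultraproduct of the tuples $b(\zeta_j)$ is admissible. As the ultrafilter was arbitrary, these tuples and their transposes converge strongly to $s$.

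It remains to estimate the tensor sum. Write $\zeta:=\zeta_j$, $q:=\zeta\zeta^*$ and $K_i:=\zeta g_i^{(N)}\zeta^*$. Then
\begin{equation}\label{eq:correlation}
\Bigl\langle\zeta,\sum_i(\tilde a_i\otimes b_i^{(j)})\zeta\Bigr\rangle=\sum_i\tr(\tilde a_iK_i)+\varepsilon\sum_i\tr(\tilde a_iq\tilde a_iq).
\end{equation}
By (b) and \eqref{eq:coefficients} we have $\sum_iK_i^*K_i\le\Lambda^2$. By \eqref{eq:models} and the Cauchy--Schwarz inequality, the first sum has absolute value at most $3\Lambda\sqrt r$. For the second sum, let $f:=1_{[0,1/4]}(q)$, so that $q\ge(1-f)/4$. Using (c) and \eqref{eq:models}, we get
\[
\tr(\tilde a_iq\tilde a_iq)\ge\frac1{16}\|(1-f)\tilde a_i(1-f)\|_2^2\ge\frac1{16}\bigl(\tr(\tilde a_i^2)-2\|\tilde a_i\|^2\,\tr(f)\bigr)\ge\frac1{20}.
\]
Hence \eqref{eq:correlation} is at least $r^{3/4}/(80\Lambda)-3\Lambda\sqrt r$. Since $\Lambda$ is an absolute constant, there is $r_0\ge4^6$ such that this exceeds $2r^{2/3}$ for all $r\ge r_0$. Finally $\langle\zeta,\zeta\rangle\le1$, so the same lower bound holds for $\xi_j$.
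\end{proof}

\section{A selfless algebra whose tensor square is not selfless}

In this section we assemble the matrices from Theorem~\ref{MatrixTheorem} into a simple \Cs-algebra, and prove Theorem~\ref{MainTheorem} and Corollary~\ref{MaxCorollary}. Fix $r\ge r_0$ and put $\lambda:=r^{2/3}$, so that $\lambda\ge4\sqrt r$.

Let $(x_t)_{t\ge1}$ be a sequence in which every $m\times n$ matrix over $\cP\odot\cP$ with $m<\theta n$ and with coefficients in $\mathbb Q+\mathrm i\mathbb Q$ occurs infinitely often. For each $t$, apply Theorem~\ref{MatrixTheorem} to $x_t$ and put $h^t:=a^{(j)}\oplus b^{(j)}$ for some large $j=j(t)$. By a diagonal argument we can arrange that $(h^t)_t$ converges strongly to $s$. Let $k_t$ be the size of the matrices in $h^t$. By construction there is a unit vector $\xi$ with
\begin{equation}\label{eq:test}
x_t(h^t,h^t)\,\xi=0,\qquad\Bigl\langle\xi,\Bigl(1\otimes\sum_ih_i^t\otimes h_i^t\Bigr)\xi\Bigr\rangle\ge2\lambda .
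\end{equation}

Let $B_j\subseteq\prod_{t\ge j}M_{k_t}$ be the unital \Cs-algebra generated by the elements $X_i^{(j)}:=(h_i^t)_{t\ge j}$. For $t,l\ge j$ we have evaluation maps $\pi_t\colon B_j\to M_{k_t}$ and restriction maps $B_j\to B_l$, $y\mapsto y|_l$. By strong convergence, $X_i^{(j)}\mapsto s_i$ defines a surjection $q_j\colon B_j\to\cS$, and
\begin{equation}\label{eq:tail}
\lim_{l\to\infty}\bigl\|y|_l\bigr\|=\|q_j(y)\|
\end{equation}
for all matrices $y$ over $B_j$.

Choose integers $m_t\ge1$ such that the numbers $\delta_j:=\sum_{t\ge j}k_t/m_t$ satisfy $\delta_1\le\theta/8$. Put $n_1:=1$, $n_{j+1}:=2n_j(m_j+k_j)$ and $A_j:=M_{n_j}(B_j)$. Amplifying the unital embeddings
\[
B_j\longrightarrow M_{2(m_j+k_j)}(B_{j+1}),\qquad y\longmapsto\diag\bigl(\underbrace{y|_{j+1},\dots,y|_{j+1}}_{m_j},\pi_j(y)\bigr)\otimes1_2 ,
\]
we obtain unital embeddings $A_j\subseteq A_{j+1}$. Let $A$ be the inductive limit.

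For $l>j$, the image in $A_l$ of an element $y\in A_j$ is a direct sum of copies of $y|_l$ and a scalar matrix. Let $p_{j,l}\in M_{n_l}(\C)$ be the diagonal projection which supports the copies of $y|_l$. It commutes with $A_j$, and
\begin{equation}\label{eq:corner}
\tr(p_{j,l})=\prod_{t=j}^{l-1}\frac{m_t}{m_t+k_t}\ge1-\delta_j .
\end{equation}
Finally, let $\tau_j$ be the tracial state $\tr\otimes(\tau\circ q_j)$ on $A_j$.

\begin{proposition}\label{prop:selfless}
The \Cs-algebra $A$ is separable, simple, unital and quasidiagonal, and $A\cong A\otimes M_{2^\infty}$. Its only quasitrace is the tracial state $\tau_A$ given by $\tau_A(y)=\lim_j\tau_j(y)$ for $y\in\bigcup_jA_j$. The \Cs-probability space $(A,\tau_A)$ is selfless.
\end{proposition}

\begin{proof}
The factors $1_2$ in the connecting maps ensure that $A\cong A\otimes M_{2^\infty}$. The $A_j$ are separable and residually finite-dimensional, so $A$ is separable and quasidiagonal. If $y\in A_j$ is non-zero, then $\pi_t(y)\ne0$ for some $t\ge j$. The image of $y$ in $A_{t+1}$ then has a non-zero scalar entry, so it generates $A_{t+1}$ as an ideal. Hence $A$ is simple.

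Any weak$^*$ cluster point of state extensions of the $\tau_j$ is a tracial state on $A$. Now let $\rho$ be an arbitrary quasitrace on $A$, and fix $j$. Since $\rho$ restricts to $\tr$ on $M_{n_l}(\C)$, the formula
\[
\rho_l(y):=\tr(p_{j,l})^{-1}\rho(p_{j,l}\,y)
\]
defines a quasitrace on $A_j$ for every $l>j$. For selfadjoint $y\in A_j$, linearity of $\rho$ on $\Cs(1,y,p_{j,l})$ and \eqref{eq:corner} give
\[
|\rho_l(y)|\le\bigl\|y|_l\bigr\|,\qquad|\rho(y)-\rho_l(y)|\le2\delta_j\|y\|.
\]
By the first inequality and \eqref{eq:tail}, every cluster point of $(\rho_l)_l$ descends to a quasitrace on $M_{n_j}(\cS)$. This algebra is exact and monotracial, so by Theorem~\ref{thm:cited}(i) the cluster point equals $\tau_j$. The second inequality now yields $|\rho(y)-\tau_j(y)|\le2\delta_j\|y\|$. Since $\delta_j\to0$, we obtain $\rho=\lim_j\tau_j$ on the dense subalgebra $\bigcup_jA_j$.

Thus $A$ has exactly one quasitrace, and it is a trace. Selflessness follows from Theorem~\ref{thm:cited}(ii) and (iii).
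\end{proof}

We turn to the tensor square. Put
\[
H:=\sum_{i=1}^rX_i^{(1)}\otimes X_i^{(1)}\in A\otimes A,\qquad c:=(H-\lambda)_+ .
\]
For $l>1$ the diagonal projection $p_l:=p_{1,l}\otimes p_{1,l}$ commutes with $A_1\otimes A_1$, and $\tr(p_l)\ge1-\theta/4$ by \eqref{eq:corner}. Inside $A_l\otimes A_l=M_{n_l^2}(B_l\otimes B_l)$ we have
\begin{equation}\label{eq:H}
p_lH=p_l\otimes\sum_iX_i^{(l)}\otimes X_i^{(l)} .
\end{equation}
For some large $l_0$ we can choose a diagonal scalar projection $\beta\in A_{l_0}\otimes A_{l_0}$ with
\[
\theta/4<\tr(\beta)\le\theta/2 .
\]
At all later stages $\beta$ is again a diagonal scalar projection with the same normalised trace.

\begin{proposition}\label{prop:failure}
We have $d_{\tau_A\otimes\tau_A}(c)\le\theta/4<d_{\tau_A\otimes\tau_A}(\beta)$, but $c\not\precsim\beta$ in $A\otimes A$.
\end{proposition}

\begin{proof}
Let $f\colon\R\to[0,1]$ be a continuous function which vanishes on $(-\infty,\lambda]$. Since $\|\sum_is_i\otimes s_i\|\le\lambda$, equation \eqref{eq:H} shows that $q_l\otimes q_l$ annihilates $p_lf(H)$. Therefore
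\[
(\tau_A\otimes\tau_A)(f(H))=\lim_{l\to\infty}(\tau_l\otimes\tau_l)(f(H))\le\sup_l\,\tr(1-p_l)\le\theta/4 .
\]
This proves the first assertion.

Suppose that $c\precsim\beta$. Then $\|x^*\beta x-c\|<1$ for some $x\in A\otimes A$. By density we may assume that $x\in M_{n_l^2}(B_l\otimes B_l)$ for some $l>l_0$, and that the entries of $x$ are polynomials in the elements $X_i^{(l)}\otimes1$ and $1\otimes X_i^{(l)}$ with coefficients in $\mathbb Q+\mathrm i\mathbb Q$. Then $\beta xp_l$ is an $m\times n$ submatrix of $x$ with
\[
\frac mn=\frac{\tr(\beta)}{\tr(p_l)}\le\frac{\theta/2}{3/4}<\theta .
\]
Hence there is $t\ge l$ with $\beta xp_l=x_t(X^{(l)},X^{(l)})$. Compress $x^*\beta x-c$ by $p_l$ and apply the representation $\pi_t\otimes\pi_t$ of $B_l\otimes B_l$. By \eqref{eq:H} we obtain
\[
\Bigl\|x_t(h^t,h^t)^*x_t(h^t,h^t)-1_n\otimes\Bigl(\sum_ih_i^t\otimes h_i^t-\lambda\Bigr)_+\Bigr\|<1 .
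\]
In the vector state given by \eqref{eq:test}, the first operator has expectation $0$ and the second has expectation at least $\lambda>1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainTheorem}]
The properties of $A$, including (i), are contained in Proposition~\ref{prop:selfless}.

\emph{About (ii)}: The only tracial state on $A\otimes A$ is $\tau_A\otimes\tau_A$, and strict comparison with respect to it fails by Proposition~\ref{prop:failure}. Since $A\otimes A$ has a tracial state, it is not purely infinite. By Theorem~\ref{thm:cited}(iii) and (iv), it is not selfless with respect to any state.

\emph{About (iii)}: The algebra $A\otimes A$ is simple and unital, and it absorbs $M_{2^\infty}$. As $c\not\precsim\beta$, Theorem~\ref{thm:cited}(ii) provides a quasitrace $\rho$ with
\begin{equation}\label{eq:wild}
d_\rho(c)\ge d_\rho(\beta)=\tr(\beta)>\theta/4 .
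\end{equation}
By Proposition~\ref{prop:failure} we have $\rho\ne\tau_A\otimes\tau_A$, so $\rho$ is not a trace.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{MaxCorollary}]
Let $\rho$ be as in \eqref{eq:wild}. Choose a continuous function $f\colon\R\to[0,1]$ which vanishes on $(-\infty,\lambda]$ and satisfies $\rho(f(H))>\theta/4$. The formula $\rho_l(y):=\tr(p_l)^{-1}\rho(p_ly)$ defines quasitraces on $B_1\otimes B_1$ with
\[
\rho_l(f(H))\ge\rho(f(H))-\theta/4>0 .
\]
Let $\rho_\infty$ be a cluster point of $(\rho_l)_l$, so that $\rho_\infty(f(H))>0$.

Let $I\subseteq B_1\otimes B_1$ be the closed ideal of those elements whose images in $B_l\otimes B_l$ tend to zero in norm. Since $\rho_l$ factors through $B_l\otimes B_l$, the quasitrace $\rho_\infty$ vanishes on $I$. By \eqref{eq:tail}, the quotient $(B_1\otimes B_1)/I$ is generated by two commuting admissible tuples, so it is a quotient of $\cS\otimes_{\max}\cS$. Thus $\rho_\infty$ induces a quasitrace on $\cS\otimes_{\max}\cS$ which does not vanish on $f(\sum_is_i\otimes s_i)$. On the other hand, the only tracial state on $\cS\otimes_{\max}\cS$ factors through $\cS\otimes\cS$, where this element is zero.
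\end{proof}

\begin{thebibliography}{99}

\bibitem{AGKP25} T.~Amrutam, D.~Gao, S.~Kunnawalkam Elayavalli and G.~Patchell, \emph{Strict comparison in reduced group \Cs-algebras}, Invent. Math. \textbf{242} (2025).

\bibitem{BH82} B.~Blackadar and D.~Handelman, \emph{Dimension functions and traces on \Cs-algebras}, J. Funct. Anal. \textbf{45} (1982), 297--340.

\bibitem{BR26} B.~Blackadar and M.~R{\o}rdam, \emph{On the OpenAI resolution of the quasitrace problem for \Cs-algebras}, arXiv:2612.08292.

\bibitem{Bro07} N.~P.~Brown, \emph{Inductive limits, unique traces and tracial rank zero}, Bull. Lond. Math. Soc. \textbf{39} (2007), 377--383.

\bibitem{Dad00} M.~Dadarlat, \emph{Nonnuclear subalgebras of AF algebras}, Amer. J. Math. \textbf{122} (2000), 581--597.

\bibitem{DO82} A.~M.~Davie and B.~{\O}ksendal, \emph{Analytic capacity and differentiability properties of finely harmonic functions}, Acta Math. \textbf{149} (1982), 127--152.

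\bibitem{GJKPR26} D.~Gao, M.~Junge, S.~Kunnawalkam Elayavalli, G.~Patchell and L.~Robert, \emph{Selfless \Cs-correspondences, operator valued \Cs-probability spaces and completely positive maps}, arXiv:2607.20361.

\bibitem{Gou26} M.~Gould, \emph{The selfless dichotomy}, arXiv:2606.09654.

\bibitem{GR26} M.~Gould and L.~Robert, \emph{Regularity and selfless cp maps}, arXiv:2610.34000.

\bibitem{Haa14} U.~Haagerup, \emph{Quasitraces on exact \Cs-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{36} (2014), 67--92.

\bibitem{HT05} U.~Haagerup and S.~Thorbj{\o}rnsen, \emph{A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group}, Ann. of Math. \textbf{162} (2005), 711--775.

\bibitem{Hir76} M.~W.~Hirsch, \emph{Differential topology}, Graduate Texts in Mathematics 33, Springer, 1976.

\bibitem{JP95} M.~Junge and G.~Pisier, \emph{Bilinear forms on exact operator spaces and $B(H)\otimes B(H)$}, Geom. Funct. Anal. \textbf{5} (1995), 329--363.

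\bibitem{Kat66} T.~Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. \textbf{162} (1966), 258--279.

\bibitem{KP26} M.~Klisse and M.~Pagliero, \emph{A new characterisation of selflessness}, arXiv:2610.32395.

\bibitem{KE26} S.~Kunnawalkam Elayavalli, \emph{On a selfless path}, arXiv:2611.39904.

\bibitem{MR17} T.~Mei and \'E.~Ricard, \emph{Free Hilbert transforms}, Duke Math. J. \textbf{166} (2017), 2153--2182.

\bibitem{MS86} V.~D.~Milman and G.~Schechtman, \emph{Asymptotic theory of finite dimensional normed spaces}, Lecture Notes in Mathematics 1200, Springer, 1986.

\bibitem{OAI26} OpenAI, \emph{A counterexample to Kaplansky's quasitrace conjecture and failure of tensor-product stable finiteness}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Oza25} N.~Ozawa, \emph{Proximality and selflessness for group \Cs-algebras}, arXiv:2508.07938.

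\bibitem{Pis96} G.~Pisier, \emph{The operator Hilbert space $OH$, complex interpolation and tensor norms}, Mem. Amer. Math. Soc. \textbf{122} (1996), no.~585.

\bibitem{Ran98} N.~Randrianantoanina, \emph{Hilbert transform associated with finite maximal subdiagonal algebras}, J. Austral. Math. Soc. Ser. A \textbf{65} (1998), 388--404.

\bibitem{Rob25} L.~Robert, \emph{Selfless \Cs-algebras}, Adv. Math. \textbf{478} (2025).

\bibitem{Rob26} L.~Robert, \emph{Strict comparison and selflessness}, arXiv:2609.15776.

\bibitem{Ror92} M.~R{\o}rdam, \emph{On the structure of simple \Cs-algebras tensored with a UHF-algebra, II}, J. Funct. Anal. \textbf{107} (1992), 255--269.

\bibitem{Vil98} J.~Villadsen, \emph{Simple \Cs-algebras with perforation}, J. Funct. Anal. \textbf{154} (1998), 110--116.

\end{thebibliography}

\end{document}
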